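\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{rema}[prop]{Remark}
\newtheorem{defi}[prop]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\p}{\partial}
\newcommand{\jx}{\langle x\rangle}
\newcommand{\jy}{\langle y\rangle}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Ric}{Ric}

\begin{document}

\title[Minimizing and stable horospheres]{Minimizing and stable horospheres in asymptotically hyperbolic manifolds with scalar curvature $R\geq -6$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the hyperbolic counterpart of Schoen's conjecture on area-minimizing surfaces, as proposed by Ji, Shi and Zhu: an asymptotically hyperbolic $3$-manifold with $R\geq-6$ in which a boundary with a noncompact component minimizes area minus twice the volume is hyperbolic space. Any decay order $\tau>1$ suffices, so the mass need not be defined. The statement is false for every $\tau<1$ and in every dimension $n\geq4$. For surfaces that are only stable, the asymptotically flat picture does not carry over. Every end of positive mass, Schwarzschild--anti-de Sitter included, carries for each point at infinity a foliation by complete stable planes with $H=2$. Their total curvature recovers the mass, and they are the only noncompact stable surfaces with $H=2$ that enclose a large ball.
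\end{abstract}

\maketitle

\section{Introduction}

We begin with the manifolds to be studied. Write the metric of $\HH^n$ as $b=dr^2+\sinh^2r\,\sigma$, where $r$ is the distance to a point $o$ and $\sigma$ is the round metric.

\begin{defi}\label{ah}
A complete, connected, oriented, noncompact manifold $(M^n,g)$ is asymptotically hyperbolic (AH) of order $\tau>0$ if the complement of a compact set is a finite union of ends, each identified with $\{r>r_0\}\subset\HH^n$ in such a way that
$$|\nabla^j(g-b)|_b=O(e^{-\tau r})\quad\text{for all }j\geq0 .$$
For $n=3$, an end has mass aspect $h$, a symmetric $2$-tensor on $\Sp^2$, if $g-b-h/(3\sinh r)$ satisfies these bounds with $\tau=4$.
\end{defi}

Large isoperimetric regions in such a manifold may drift away, exhaust the manifold, or keep cutting through a compact set. Ji, Shi and Zhu \cite{JSZ} studied these possibilities when $n=3$, $R\geq-6$ and $h$ is a positive multiple of $\sigma$. They excluded the first and showed that the third produces a noncompact stable surface with mean curvature $H=2$. Chodosh, Eichmair, Shi and J.~Zhu \cite{CESZ}, building on \cite{NT,Ch,JSZ}, later identified the large isoperimetric regions for these asymptotics. Their proof uses a bound on the Hawking mass of closed surfaces, and does not determine which noncompact surfaces exist.

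In asymptotically flat $3$-manifolds with $R\geq0$ there are two basic theorems on this question. A noncompact area-minimizing boundary exists only in $\R^3$; this was conjectured by Schoen and proved by Chodosh and Eichmair, see \cite{CCE}. If the metric is asymptotically Schwarzschild with positive mass, there is not even a noncompact properly embedded stable minimal surface, by Carlotto \cite{Ca}. Both theorems are discussed in \cite[Section 1]{JSZ} as models for the hyperbolic case, and an analogue of the first is proposed there for all AH manifolds. We show that the first has a hyperbolic analogue and the second does not.

\begin{defi}\label{minimizing}
A set $\Omega\subset M^n$ of locally finite perimeter is minimizing if no compactly supported change of $\Omega$ lowers the brane action
$$\Area(\p\Omega)-(n-1)\Vol(\Omega),$$
computed in a bounded open set containing the change.

For $n=3$, a stable surface is a connected, noncompact, properly embedded surface $\Sigma$ without boundary, with unit normal $\nu$ and $H=\Div_\Sigma\nu=2$, such that
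$$\int_\Sigma(\Ric(\nu,\nu)+|A|^2)f^2\leq\int_\Sigma|\nabla f|^2\quad\text{for all }f\in C_0^\infty(\Sigma).$$
\end{defi}

Horoballs in $\HH^n$ are minimizing. Our main result is the following.

\begin{theo}\label{rigidity}
Let $(M^3,g)$ be AH of order $\tau>1$ with $R\geq-6$. If the boundary of a minimizing set has a noncompact component, then $(M,g)$ is isometric to $\HH^3$.
\end{theo}

The definition of mass requires $\tau>3/2$ and an integrability condition on $R+6$, see \cite{CH}. Neither is assumed here. The application that motivated the question follows.

\begin{coro}\label{iso}
Let $(M^3,g)$ be AH of order $\tau>1$ with $R\geq-6$. Suppose that isoperimetric regions converge locally to a set $\Omega$, and that $\p\Omega$ has a noncompact component with $H=2$. Then $\Omega$ is minimizing, and hence $(M,g)$ is isometric to $\HH^3$.
\end{coro}

Both the decay threshold and the dimension in Theorem \ref{rigidity} are sharp. We do not treat the borderline order $\tau=1$.

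\begin{theo}\label{sharp}
\begin{enumerate}
\item For every $0<\tau<1$ there is an AH metric of order $\tau$ on $\R^3$ with $R>-6$ which is foliated by planes that bound minimizing sets.
\item Every one-ended AH manifold of dimension $n\geq4$ and order $\tau>n-1$ contains a minimizing set whose boundary has a noncompact component.
\end{enumerate}
\end{theo}

We turn to stable surfaces. For a point $\xi$ of the sphere at infinity of an end, the \emph{half-space coordinates at $\xi$} are those in which $b=z^{-2}(|dx|^2+dz^2)$, $o=(0,1)$ and $\xi=\infty$.

\begin{theo}\label{structure}
Let $(M^3,g)$ be AH of order $\tau>1$ with $R\geq-6$. Every stable surface $\Sigma$ is conformal to $\mathbb C$ and converges to a single point $\xi$ at infinity. Outside a compact set it is a graph
$$z=(\varepsilon+o(1))\,|x|^\alpha,\qquad \varepsilon>0,\quad 0\leq\alpha<1,$$
in the half-space coordinates at $\xi$, and $\int_\Sigma K=2\pi\alpha$. If $\alpha=0$, then $\Sigma$ is flat and totally umbilic, and $R=-6$ along $\Sigma$.
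\end{theo}

For an end with mass aspect $h$, put
$$m(\xi)=\frac1{16\pi}\int_{\Sp^2}(1-\xi\cdot\theta)\,\tr_\sigma h\;d\sigma(\theta).$$
We say that the end has \emph{positive mass} if $m(\xi)>0$ for all $\xi\in\Sp^2$. By the positive mass theorem \cite{W,CH,HJM}, this holds whenever $M$ has one end, $R\geq-6$ and $M$ is not $\HH^3$. For Schwarzschild--anti-de Sitter of mass $m$ one has $h=2m\sigma$ and $m(\xi)\equiv m$.

\begin{theo}\label{foliation}
Let $(M^3,g)$ be AH of order $\tau>1$ with $R\geq-6$, and consider an end of positive mass. There are $\varepsilon_0>0$ and $r_*>0$ with the following properties.
\begin{enumerate}
\item For each $\xi\in\Sp^2$, a neighborhood of $\Sp^2\setminus\{\xi\}$ in the end is foliated by stable planes $\Sigma_{\xi,\varepsilon}$, $0<\varepsilon<\varepsilon_0$, where $\xi$ and $\varepsilon$ are as in Theorem \ref{structure}. They satisfy
$$\int_{\Sigma_{\xi,\varepsilon}}K=8\pi\,m(\xi)\,\varepsilon+O(\varepsilon^2).$$
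\item Let $\Sigma\subset\{r>r_*\}$ be a stable surface whose normal points away from the side containing $\{r=r_*\}$. Then $\Sigma$ is one of the $\Sigma_{\xi,\varepsilon}$.
\end{enumerate}
\end{theo}

\begin{rema}
The rigidity theorem of \cite{JSZ} assumes $\int K\leq0$. Theorem \ref{foliation} shows that stability cannot replace this assumption, even in exact Schwarzschild--anti-de Sitter. The case $\alpha=0$ also occurs with positive mass, in the metrics of Chru\'sciel and Delay \cite{CD} that are hyperbolic on a half-space. By Theorem \ref{rigidity}, none of these surfaces bounds a minimizing set.
\end{rema}

The key step is Theorem \ref{structure}. We use convexity and the conformal type to find the point $\xi$, and the intrinsic area growth of stable surfaces to get a scale-invariant gradient estimate. The resulting ends resemble those of Bryant's catenoid cousins \cite{Br}. A calibration shows that a minimizing end has $\alpha=0$. We then extend to planes the splitting argument that Andersson, Cai and Galloway \cite{ACG} gave for compact minimizers of the brane action. The leading term in Theorem \ref{foliation} comes from the mean curvature of coordinate horospheres, which Jang and Miao \cite{JM} used to compute the mass. Asymptotically flat counterparts of Theorem \ref{sharp}(2) were obtained by Eichmair and Koerber \cite{EK} and by He, Shi and Yu \cite{HSY}.

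Section 2 collects known facts and a first consequence of convexity. Section 3 proves Theorem \ref{structure}, Section 4 proves Theorem \ref{rigidity} and Corollary \ref{iso}, and Section 5 proves Theorem \ref{foliation}. The examples are in Section 6. The constant $C$ may change from one occurrence to the next.

\section{Preliminary}

Put $\jx=(1+|x|^2)^{1/2}$. In the half-space coordinates at $\xi$,
\begin{equation}\label{coords}
\cosh r=\frac{\jx^2+z^2}{2z},\qquad \sigma=\frac{4|dx|^2}{\jx^4},\qquad 1-\xi\cdot\theta=\frac2{\jx^2}.
\end{equation}
The vector field $X=-z\p_z$ has unit $b$-length and points away from $\xi$. It satisfies
\begin{equation}\label{X}
\Div_bX=n-1,\qquad X(r)=\coth r\;\frac{\jx^2-z^2}{\jx^2+z^2}.
\end{equation}

Until the end of Section 5, $(M^3,g)$ is AH of order $\tau>1$ with $R\geq-6$. Decreasing $\tau$, we assume $1<\tau<2$.

Consider a graph $z=e^{w(x)}$ with downward normal, and let $W=(1+|\nabla z|^2)^{1/2}$. Derivatives of graph functions are Euclidean. The hyperbolic mean curvature is $H_b=z\Div(\nabla z/W)+2/W$, which we rewrite in two ways:
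\begin{align}
\Div\frac{\nabla w}{W}&=\frac{H_b-2}{z^2}-\frac{(W-1)^2}{Wz^2},\label{div}\\
\frac{W(H_b-2)}{z^2}&=\Big(\delta_{ij}-\frac{z_iz_j}{W^2}\Big)w_{ij}+\Big(\frac1{W^2}-\frac2{1+W}\Big)|\nabla w|^2 .\label{nondiv}
\end{align}
The coefficient of $|\nabla w|^2$ in \eqref{nondiv} is $O(|\nabla z|^2)$.

For any surface put $Q=\frac12(R+6+|\mathring A|^2)\geq0$. The Gauss equation reads
\begin{equation}\label{gauss}
\Ric(\nu,\nu)+|A|^2=Q-K+\tfrac34(H^2-4).
\end{equation}
Let $D_s$ denote an intrinsic disc of radius $s$. On a complete plane with integrable curvature one has \cite{Sh}
\begin{equation}\label{total}
\int K=2\pi-\lim_{s\to\infty}\frac{2\Area(D_s)}{s^2}.
\end{equation}
On a surface conformal to $\mathbb C$, $\eta_k$ denotes logarithmic cut-off functions: they have compact support, take values in $[0,1]$, equal $1$ on an exhaustion, and satisfy $\int|\nabla\eta_k|^2\to0$.

The next lemma collects known results.

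\begin{lemm}\label{known}
Let $\Sigma$ be a stable surface.
\begin{enumerate}
\item $|A|\leq C$, where $C$ depends only on $(M,g)$.
\item There is $\varphi>0$ with $\Delta\varphi+(Q-K)\varphi=0$. The metric $\varphi^2g_\Sigma$ is complete and has curvature $\varphi^{-2}(Q+|\nabla\log\varphi|^2)$. Hence $\int_\Sigma(Q+|\nabla\log\varphi|^2)\leq2\pi$, and $\Sigma$ is conformal to $\mathbb C$ or is a flat cylinder.
\item $\Area(D_s)\leq Cs^2$ for every intrinsic disc, with a universal constant $C$.
\item Let $\Sigma_j$ be stable surfaces and let $p_j\in\Sigma_j$ diverge in an end. Move $p_j$ to a fixed point by an isometry of $\HH^3$. Then a subsequence of the pointed immersions converges smoothly to a horosphere.
\end{enumerate}
\end{lemm}

Part (1) is the curvature estimate of \cite{RST}. In (2), the existence of $\varphi$ is from \cite{FS} and the completeness is from \cite[Theorem 1]{FC}, whose proof uses only the equation for $\varphi$ and $Q\geq0$. The rest of (2) follows from the theorems of Cohn-Vossen and Huber \cite{H1}. Part (3) is Pogorelov's estimate for complete surfaces with $-\Delta+K\geq0$; see \cite[Section 2]{MPR}. In (4), the limit exists by (1). It is a complete noncompact stable immersion with $H=2$ in $\HH^3$, hence a horosphere by \cite{dS}.

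\begin{lemm}\label{direction}
In Lemma \ref{known}(4), after passing to a further subsequence, one of the following holds.
\begin{enumerate}
\item The images of $o$ converge to the center at infinity of the limit horosphere.
\item $\Sigma_j$ bounds a convex subset of a half-space $P_j\subset\HH^3$, its normal points out of this subset, and $\operatorname{dist}(o,P_j)\to\infty$.
\end{enumerate}
\end{lemm}

\begin{proof}
Suppose the images of $o$ converge to a point $o_\infty$ at infinity other than the center. On the horosphere, the Busemann function of $o_\infty$ has a nondegenerate minimum, at which the normal points to $o_\infty$. So for large $j$ there is $q_j\in\Sigma_j$, at bounded distance from $p_j$, at which the $b$-normal is $-\p_r$.

Let $P_j$ be the closed half-space beyond $q_j$ whose boundary is perpendicular to the segment $oq_j$ at $q_j$. Let $P_j'\supset P_j$ be the open half-space obtained by moving this boundary a unit distance towards $o$. By Lemma \ref{known}(4), the $b$-principal curvatures of $\Sigma_j\cap P'_j$ are positive for large $j$.

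The component $S$ of $\Sigma_j\cap P_j'$ through $q_j$ separates $P'_j$. The side opposite to $\nu$, closed up in $P_j'$, is connected and locally convex. It is therefore convex, by the Tietze--Nakajima theorem in the Klein model. The tangent plane at $q_j$ supports it, so it lies in $P_j$. Thus $S$ is open and closed in $\Sigma_j$, and $S=\Sigma_j$.
\end{proof}

We also use the standard compactness and regularity theory for almost minimizers of perimeter \cite{Ma}. Since $M$ has bounded geometry, it gives the following for every minimizing set $\Omega$. The area of $\p\Omega$ in unit balls is uniformly bounded. The boundary is smooth, and each noncompact component is a stable surface for the outward normal. Finally, there is $d_0>0$, depending only on $(M,g)$, such that the normal exponential map embeds $\p\Omega\times(-2d_0,2d_0)$. The last fact holds because pointed sequences of minimizing boundaries subconverge smoothly with multiplicity one.

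\section{Stable surfaces near the infinity}

Fix a stable surface $\Sigma$. By Lemma \ref{known}(2) it has at most two ends, each conformal to a punctured disc.

\begin{prop}\label{graph}
Each end of $\Sigma$ converges to a point $\xi$ at infinity. In the half-space coordinates at $\xi$, it is a graph $z=e^{w(x)}$ over $\{|x|>t_0\}$ with downward normal, and $|\nabla z|+z/|x|\to0$ as $|x|\to\infty$.
\end{prop}

\begin{proof}
The second case of Lemma \ref{direction} cannot occur for a fixed surface. Hence $\nu-\p_r\to0$ at infinity. For large $r_1$, let $E$ be the component of $\Sigma\cap\{r>r_1\}$ that contains the given end. It separates the simply connected region $\{r>r_1\}$. Radial rays always cross it in the direction of $\nu$, so each crosses it at most once. The radial projection $\pi:E\to\Sp^2$ is therefore injective and quasiconformal. It extends over the puncture as a homeomorphism. Its value $\xi$ at the puncture is the limit of $E$, and $\xi\notin\pi(E)$.

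Take a divergent sequence $p_j\in E$ and pass to a limit horosphere. Its center $o_\infty$ is the limit of the images of $o$. The maps $\pi$ converge to the projection of the horosphere from $o_\infty$, which is a diffeomorphism onto $\Sp^2\setminus\{o_\infty\}$. Since $\pi$ omits $\xi$, the images of $\xi$ must converge to $o_\infty$ too. So $\nu$, $\p_r$ and $X$ at $p_j$ have the same limit.

It follows that $\nu-X\to0$ along $E$ and, by \eqref{X}, that $z/\jx\to0$. As $E$ converges to $\xi$, we get $|x|\to\infty$. Vertical projection is thus a connected finite covering of $\{|x|>t_0\}$ for large $t_0$. The sheets are ordered by height because $E$ is embedded, so there is only one.
\end{proof}

By \eqref{coords} and Lemma \ref{known}(1), this graph satisfies
\begin{equation}\label{q}
\frac{|H_b-2|}{z^2}\leq C\frac{e^{-\tau r}}{z^2}\leq Cq,\qquad q:=z^{\tau-2}|x|^{-2\tau}.
\end{equation}
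We have no lower bound for $z$ yet. Stability supplies one in integral form.

\begin{lemm}\label{integral}
As $t\to\infty$, $\int_{t<|x|<2t}q\,dx\leq t^{2-2\tau+o(1)}$.
\end{lemm}

\begin{proof}
By H\"older's inequality it suffices to show $\int_{t<|x|<2t}z^{-2}dx\leq t^{2+o(1)}$. This integral is comparable to the area of the graph over the annulus. Let $\zeta$ be a conformal coordinate on the end, with the puncture at $\infty$. The map $\zeta\mapsto x$ is quasiconformal with dilatation tending to $1$, so $|\zeta|=|x|^{1+o(1)}$. It is therefore enough to bound the area of $T_t=\{t<|\zeta|<2t\}$ by $t^{2+o(1)}$. This is clear for a flat cylinder.

Otherwise $\Sigma=\mathbb C$ and $\varphi^2g_\Sigma=e^{2\psi}|d\zeta|^2$ is complete, with a finite curvature measure $\mu\geq0$. By Huber \cite{H2},
$$\psi(\zeta)=\text{const}-\frac1{2\pi}\int\log\frac{|\zeta-\zeta'|}{|\zeta'|}\,d\mu(\zeta').$$
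On $T_t$, the part of $\mu$ outside $\{t/2<|\zeta'|<4t\}$ contributes at most a constant to $\psi$. The remaining part has mass $o(1)$. By Jensen's inequality, the Euclidean mean of $e^{4\psi}$ over $T_t$ is bounded.

The function $\log\varphi$ has finite Dirichlet integral, so its mean over $T_t$ is $o(\log t)$. By Trudinger's inequality, the mean of $\varphi^{-4}$ over $T_t$ is at most $t^{o(1)}$. The Cauchy--Schwarz inequality now gives $\int_{T_t}e^{2\psi}\varphi^{-2}\leq t^{2+o(1)}$.
\end{proof}

\begin{lemm}\label{gradient}
$|\nabla w|\leq C/|x|$ for large $|x|$.
\end{lemm}

\begin{proof}
Let $N=|\nabla w|+\sqrt q$ and suppose that $|x|N$ is unbounded at infinity. The usual point selection gives $x_j\to\infty$ and $d_j\leq|x_j|/2$ such that, with $N_j=N(x_j)$, we have $d_jN_j\to\infty$ and $N\leq2N_j$ on $\{|x-x_j|<d_j\}$. Put
$$w_j(y)=w(x_j+y/N_j)-w(x_j),\qquad q_j(y)=N_j^{-2}q(x_j+y/N_j).$$
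Then $|\nabla w_j|\leq2$, the functions $\log q_j$ are uniformly Lipschitz, and $\int q_j\,dy\to0$ by Lemma \ref{integral}. So $q_j\to0$ locally uniformly, and $|\nabla w_j(0)|\to1$.

By \eqref{nondiv}, \eqref{q}, Proposition \ref{graph} and interior $W^{2,p}$ estimates, a subsequence of $w_j$ converges in $C^1_{loc}(\R^2)$ to a harmonic function with bounded gradient. After a rotation this function is $y_1$. Constant multiples of the induced metric then converge locally uniformly to $e^{-2y_1}|dy|^2$. In this metric the rectangle $\{0<y_1<\log L,\ |y_2|<L\}$ has diameter at most $4$ and area $L-1/L$. For large $L$ this contradicts Lemma \ref{known}(3), which is invariant under scaling.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{structure}}]
By Lemma \ref{gradient}, $\log q$ has bounded oscillation on dyadic annuli. Lemma \ref{integral} then gives $q=O(|x|^{-2-\delta})$ for some $\delta>0$. The flux
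\begin{equation}\label{flux}
F(t)=\frac1{2\pi}\int_{|x|=t}\frac{x\cdot\nabla w}{|x|\,W}
\end{equation}
is bounded, and $F'\leq Ct^{-1-\delta}$ by \eqref{div}. So $F$ has a limit $\alpha$, and $F(t)\geq\alpha-Ct^{-\delta}$.

Let $\bar w(t)$ be the mean of $w$ over $\{|x|=t\}$. As $t\to\infty$, the functions $w(ty)-\bar w(t)$ subconverge in $C^1_{loc}(\R^2\setminus\{0\})$ to harmonic functions with gradient $O(1/|y|)$. Such a limit is a multiple of $\log|y|$, and the flux determines the multiple. Hence
\begin{equation}\label{slope}
\nabla w=\alpha\,x/|x|^2+o(1/|x|).
\end{equation}
Since $z/|x|\to0$, we have $\alpha\leq1$. If $\alpha=1$, then $x\cdot\nabla w>0$ for large $|x|$, so $t\bar w'\geq F\geq1-Ct^{-\delta}$. This gives $\bar w\geq\log t-C$, which again contradicts $z/|x|\to0$. Thus $\alpha<1$.

Now $|\nabla z|\leq|x|^{\alpha-1+o(1)}$. After decreasing $\delta$, the whole right side of \eqref{div} is $O(|x|^{-2-\delta})$, and $t\bar w'=\alpha+O(t^{-\delta})$. Together with \eqref{slope}, this gives $z=(\varepsilon+o(1))|x|^\alpha$ with $\varepsilon>0$.

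The induced metric on the end is therefore asymptotic to a cone of angle $2\pi(1-\alpha)>0$. So $\Sigma$ is not a flat cylinder, and it is conformal to $\mathbb C$. The curvature $K=-\frac12|\mathring A|^2+O(e^{-\tau r})$ is integrable by Lemma \ref{known}(2) and \eqref{q}. Thus $\int K=2\pi\alpha$ by \eqref{total}.

Finally, multiply $K=\Delta\log\varphi+|\nabla\log\varphi|^2+Q$ by $\eta_k$ and integrate. In the limit,
$$2\pi\alpha=\int_\Sigma\big(Q+|\nabla\log\varphi|^2\big)\geq0 .$$
If $\alpha=0$, then $Q=0$ and $\varphi$ is constant, so $K=0$.
\end{proof}

\section{Rigidity of minimizing regions}

In the next two lemmas, $\Omega$ is minimizing and $\Sigma$ is a noncompact component of $\p\Omega$.

\begin{lemm}\label{flat}
The exponent $\alpha$ of $\Sigma$ is zero.
\end{lemm}

\begin{proof}
Suppose that $\alpha>0$. Fix a large $t_0$, and for large $Z$ consider the bounded set
$$U=\{(x,z):|x|>t_0,\ e^{w(x)}<z<Z\}.$$
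We take $t_0$ and $Z$ generic. The boundary of $U$ consists of a bottom $S\subset\Sigma$, a top $T\subset\{z=Z\}$, and a vertical wall whose area is bounded independently of $Z$. The set $\Omega$ lies above $S$. Comparing $\Omega$ with $\Omega\setminus U$, we get
\begin{equation}\label{compare}
\Area(S)+\Area(\p\Omega\cap U)-2\Vol(\Omega\cap U)\leq\Area(\Omega\cap T)+C .
\end{equation}

All the sets $U$ lie in one horoball $\{z\geq c\}$. For every $c>0$, \eqref{coords} and $\tau>1$ give
$$\int_{z\geq c}e^{-\tau r}\,dV_b\leq C\int_c^\infty z^{-1-\tau}\,dz<\infty .$$
The surfaces in \eqref{compare} have uniformly bounded area in unit balls. So \eqref{compare} also holds for the metric $b$, with $C$ independent of $Z$. The field $X$ is tangent to the wall, and the divergence theorem on $\Omega\cap U$ gives
$$2\Vol_b(\Omega\cap U)\leq\int_S\langle X,\nu\rangle_b+\Area_b(\p\Omega\cap U)-\Area_b(\Omega\cap T).$$
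Hence $\int_S(1-\langle X,\nu\rangle_b)\leq C$. Letting $Z\to\infty$, we obtain
$$\int_{|x|>t_0}\frac{|\nabla w|^2}{1+W}\,dx=\int_{|x|>t_0}\frac{W-1}{z^2}\,dx<\infty .$$
This contradicts \eqref{slope}.
\end{proof}

By Theorem \ref{structure}, $\Sigma$ is a totally umbilic copy of $(\R^2,|dy|^2)$ on which $Q=0$. In Fermi coordinates write $g=dt^2+\gamma_t$ for $|t|<d_0$, with $\Omega=\{t<0\}$. The following argument is modeled on \cite{ACG}.

\begin{lemm}\label{split}
$\gamma_t=e^{2t}|dy|^2$ for small $|t|$.
\end{lemm}

\begin{proof}
\textbf{Step 1: a foliation.} Since $z\to\varepsilon$ on $\Sigma$, we have $e^{-r}\leq C\jy^{-2}$. So the curvature tensor differs from that of constant curvature $-1$ by $O(\jy^{-2\tau})$, with all derivatives. The shape operator of $\Sigma$ is the identity. The Riccati equation then gives, for small $|t|$,
\begin{equation}\label{fermi}
\gamma_t-e^{2t}|dy|^2=O(\jy^{-2\tau}),\quad\text{with all derivatives in }(y,t).
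\end{equation}

Fix $0<\delta<\tau-1$. Let $C^{k,\delta}_{-\beta}$ be the usual weighted H\"older space of functions on $\R^2$ that decay like $\jy^{-\beta}$. The Laplacian maps $C^{2,\delta}_{-\delta}$ isomorphically onto the functions of integral zero in $C^{0,\delta}_{-2-\delta}$; the inverse is the logarithmic potential.

Let $H(u)$ be the mean curvature of the graph $t=u(y)$, and let $\chi=\jy^{-4}$. By \eqref{fermi} and $2+2\delta<2\tau$, the map
$$\R\times C^{2,\delta}_{-\delta}\times\R\to C^{0,\delta}_{-2-\delta},\qquad(s,v,\lambda)\mapsto H(s+v)-2-\lambda\chi,$$
is smooth near the origin. By \eqref{gauss}, its differential there is $(s,v,\lambda)\mapsto-\Delta v-\lambda\chi$. The implicit function theorem gives functions $u_s=s+v_s$ with
$$H(u_s)=2+\lambda(s)\chi,\qquad u_0=0,\qquad\lambda(0)=0,\qquad\p_su_s|_{s=0}=1.$$
For small $|s|$, the normal speed $\varphi$ of the graphs $\Sigma_s$ lies in $[\frac12,2]$, tends to $1$ at infinity and has finite Dirichlet integral.

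\textbf{Step 2: the sign of $\lambda$.} Differentiating the mean curvature along normal trajectories gives
$$\lambda'\chi+\lambda\dot\chi=-\Delta_{\Sigma_s}\varphi-\big(Q-K+\tfrac34(H^2-4)\big)\varphi,\qquad|\dot\chi|\leq C\chi .$$
On $\Sigma_s$ we have $K=O(\jy^{-2-\delta})$, and the metric is asymptotic to $e^{2s}|dy|^2$. So $\int_{\Sigma_s}K=0$ by \eqref{total}. Multiply the equation by $\eta_k/\varphi$, integrate, and let $k\to\infty$. This gives
\begin{equation}\label{ode}
\lambda'\int_{\Sigma_s}\frac\chi\varphi+\int_{\Sigma_s}\big(Q+|\nabla\log\varphi|^2\big)\leq C|\lambda| .
\end{equation}
In particular $\lambda'\leq C|\lambda|$. As $\lambda(0)=0$, it follows that $s\lambda(s)\leq0$.

\textbf{Step 3: comparison.} For a function $u$ with small supremum and finite Dirichlet integral, define the relative action
$$\mathcal B(u)=\int_{\R^2}\Big(\sqrt{\det(\gamma_u+du\otimes du)}-1-2\int_0^u\sqrt{\det\gamma_t}\,dt\Big)dy .$$
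By \eqref{fermi}, the integrand is $O(|\nabla u|^2+\jy^{-2\tau})$. Hence $\mathcal B(\eta_ku)\to\mathcal B(u)$, and $\mathcal B(u)\geq0$ because $\Omega$ is minimizing. On the other hand,
$$\frac d{ds}\mathcal B(u_s)=\lambda(s)\int_{\Sigma_s}\chi\varphi ;$$
there is no boundary term since $|\nabla u_s|=O(\jy^{-1-\delta})$. Together with Step 2, this forces $\lambda\equiv0$. Then \eqref{ode} gives $\varphi\equiv1$ and $Q\equiv0$. So the $\Sigma_s$ are the parallel surfaces of $\Sigma$, and their shape operator is the identity.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{rigidity}}]
For $|t|<d_0$, let $\Omega_t$ be obtained from $\Omega$ by moving $\Sigma$ to the level $t$. Suppose that $\gamma_s=e^{2s}|dy|^2$ for all $s$ between $0$ and $t$. We claim that $\Omega_t$ is minimizing. Indeed, $\mathcal B(t\eta_k)\to0$. A compactly supported change that lowered the action of $\Omega_t$ could be made, for large $k$, on the set obtained by moving $\Sigma$ to the graph of $t\eta_k$. The result would have less action than $\Omega$.

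Lemma \ref{split}, applied to $\Omega_t$, shows that the set of such $t$ is open. It is also closed, so it is all of $(-d_0,d_0)$. Since $d_0$ depends only on $(M,g)$, we can repeat the argument with $\Omega_{\pm d_0/2}$, and so on. Hence the normal exponential map of $\Sigma$ is a local isometry
$$(\R^2\times\R,\ dt^2+e^{2t}|dy|^2)=\HH^3\to M,$$
and therefore a covering. An end $\{r\geq r_1\}$ of $M$ is simply connected, so it has one lift for each sheet, and these lifts are disjoint. Each lift is noncompact with compact boundary, so it contains the complement of a ball in $\HH^3$. Thus there is only one sheet.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{iso}}]
As a limit of isoperimetric regions, $\Omega$ minimizes perimeter under compactly supported changes that preserve volume. Correcting volume in one of two fixed balls shows that $\Omega$ is an almost minimizer with uniform constants. So $\p\Omega$ has bounded curvature and a tubular neighborhood of uniform width.

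Consider a compactly supported change that alters the area by $a$ and the volume by $V$. Restore the volume by $N$ disjoint bumps of fixed radius and height $O(1/N)$, placed far out on the noncompact component. Since $H=2$ there, the bumps alter the area by $-2V+O(1/N)$. Letting $N\to\infty$ gives $a-2V\geq0$. So $\Omega$ is minimizing, and Theorem \ref{rigidity} applies.
\end{proof}

\section{Foliation by stable planes}

We work in an end of positive mass, in the half-space coordinates at $\xi$. All constants are independent of $\xi$.

For a given tangent plane, $H_g-H_b$ is an affine function of the second fundamental form, with coefficients controlled by $g-b$ and its first derivatives. So on a graph with $|\nabla z|$ and $z/\jx$ small,
$$H_g-H_b=c(x,z)+c^i(x,z,\nabla z)\,z_i+c^{ij}(x,z,\nabla z)\,z\,z_{ij},$$
where all coefficients are $O(z^3\jx^{-6})$. The term $c$ is the value of $H_g-H_b$ for the coordinate horosphere through $(x,z)$. The $b$-normal and second fundamental form of this horosphere differ by $O(z/\jx)$ from those of the coordinate sphere through the same point. For the sphere,
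$$H_g-H_b=\frac12\,\p_r\frac{\tr_\sigma h}{3\sinh^3r}+O(e^{-4r})=-\frac{\tr_\sigma h}{2\sinh^3r}+O(e^{-4r}).$$
By \eqref{coords}, and in agreement with \cite{JM},
$$c=-4z^3\jx^{-6}\tr_\sigma h(x)+O(z^4\jx^{-7}).$$
These bounds persist under $z\p_z$ and under differentiation in the variable $\nabla z$.

Put $L=\frac14\jx^4\Delta$. Suppose that $\jx|\nabla w|$ is bounded and $z/\jx$ is small. By \eqref{nondiv}, the equation $H_g=2$ then takes the form
\begin{equation}\label{eq}
Lw=z\jx^{-2}\tr_\sigma h+\mathcal R,\qquad|\mathcal R|\leq Cz^2\big(1+\jx^2|\nabla^2w|\big),
\end{equation}
where $\mathcal R$ is affine in $\nabla^2w$. We solve it in the space
$$\mathcal X=\{v=\alpha\log\jx+u:\ \alpha\in\R,\ u\in W^{2,4}(\Sp^2),\ u(\xi)=0\},$$
with norm $|\alpha|+\|u\|_{W^{2,4}}$. We have $Lv=\alpha/2+\Delta_\sigma u$. So $L:\mathcal X\to L^4(\Sp^2)$ is an isomorphism, and $2\pi\alpha=\int Lv\,d\sigma$.

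\begin{proof}[\textbf{Proof of Theorem \ref{foliation}(1)}]
Let $w=\log\varepsilon+v$ with $\|v\|\leq1/16$. Then
$$z\leq C\varepsilon\jx^{1/16},\quad\jx|\nabla w|\leq C,\quad\jx^2|\nabla^2w|\leq C\big(1+\jx^{-2}|\nabla_\sigma^2u|\big).$$
Hence $|\mathcal R|\leq C\varepsilon^2(\jx^{1/8}+|\nabla^2_\sigma u|)$, and $\mathcal R$ is $O(\varepsilon^2)$ in $L^4(\Sp^2)$. Each derivative with respect to $v$ or $\log\varepsilon$ costs at most a factor $1+\log\jx$ in \eqref{eq}. So $\mathcal R$ is a $C^1$ map into $L^4(\Sp^2)$ whose derivatives are also $O(\varepsilon^2)$. The other term on the right of \eqref{eq} is $\varepsilon e^v\jx^{-2}\tr_\sigma h$, which is $O(\varepsilon)$ together with its derivatives.

By the contraction principle, for $\varepsilon\leq\varepsilon_0$ there is exactly one solution $v_\varepsilon$ with $\|v_\varepsilon\|\leq1/16$. It is smooth by elliptic regularity and depends on $\varepsilon$ in a $C^1$ way. Moreover,
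$$v_\varepsilon=\varepsilon\hat v+O(\varepsilon^2),\qquad\varepsilon\p_\varepsilon v_\varepsilon=\varepsilon\hat v+O(\varepsilon^2)\quad\text{in }\mathcal X,$$
where $L\hat v=\jx^{-2}\tr_\sigma h$. By \eqref{coords}, the coefficient of $\log\jx$ in $\hat v$ is $4m(\xi)>0$. After decreasing $\varepsilon_0$, we get
$$\frac{\p w}{\p\log\varepsilon}=1+O(\varepsilon)+\big(4m(\xi)\varepsilon+O(\varepsilon^2)\big)\log\jx\geq\frac12 .$$
So the graphs $\Sigma_{\xi,\varepsilon}$ foliate the region below $\Sigma_{\xi,\varepsilon_0}$. Each carries a positive Jacobi field and is therefore stable. By Theorem \ref{structure}, its total curvature is $2\pi\alpha=8\pi m(\xi)\varepsilon+O(\varepsilon^2)$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{foliation}(2)}]
Let $\Sigma_j\subset\{r>r_j\}$ be stable surfaces oriented as in the statement, with $r_j\to\infty$ and limit points $\xi_j$. We show that $\Sigma_j$ is a leaf for large $j$.

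The orientation excludes the second case of Lemma \ref{direction}. So the proof of Proposition \ref{graph} applies to arbitrary points $p_j\in\Sigma_j$, with $E=\Sigma_j$. In the half-space coordinates at $\xi_j$, vertical projection is then a proper local diffeomorphism $\Sigma_j\to\R^2$. Thus $\Sigma_j$ is an entire graph $z_j=e^{w_j}$, and
$$\sup\big(|\nabla z_j|+z_j/\jx\big)\to0,\qquad|H_b-2|\,z_j^{-2}\leq Cz_j\jx^{-6}=o(1)\jx^{-5}.$$

We claim that $G_j=\sup\jx|\nabla w_j|$ tends to zero. It is finite by Lemma \ref{gradient}. Choose $x_j$ with $\langle x_j\rangle|\nabla w_j(x_j)|\geq G_j/2$. If a subsequence of $G_j$ tended to infinity, rescaling by $|\nabla w_j(x_j)|$ at $x_j$ would give a nonconstant linear limit. This is impossible, as in Lemma \ref{gradient}. So $G_j$ is bounded.

By \eqref{div}, the flux \eqref{flux} satisfies, uniformly in $t$,
$$2\pi F_j(t)=o(1)-\int_{|x|<t}\frac{(W-1)^2}{Wz_j^2}\,dx .$$
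Its limit as $t\to\infty$ is nonnegative by Theorem \ref{structure}. Hence $F_j\to0$ uniformly. Now consider $w_j(\langle x_j\rangle y)-w_j(x_j)$ along a subsequence. If $x_j$ is bounded, the $C^1_{loc}$ limit is harmonic on $\R^2$ with decaying gradient. If $x_j\to\infty$, it is harmonic on $\R^2\setminus\{0\}$, with gradient $O(1/|y|)$ and zero flux. In both cases it is constant, which proves the claim.

Consequently $z_j\leq Cz_j(0)\jx^{1/16}$ for large $j$, and $z_j(0)\to0$. Interior estimates for \eqref{nondiv} bound the $L^4$ mean of $\jx^2|\nabla^2w_j|$ on each disc of center $x$ and radius $\jx/4$. Summing over dyadic annuli in \eqref{eq}, we find that $Lw_j\to0$ in $L^4(\Sp^2)$.

Let $v_j\in\mathcal X$ solve $Lv_j=Lw_j$, so that $\|v_j\|\to0$. The function $w_j-v_j$ is harmonic on $\R^2$ with logarithmic growth. So it is a constant $\log\varepsilon_j$, and $\varepsilon_j\to0$. By the uniqueness in part (1), $\Sigma_j=\Sigma_{\xi_j,\varepsilon_j}$ for large $j$.
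\end{proof}

\section{Slow decay and higher dimensions}

\begin{proof}[\textbf{Proof of Theorem \ref{sharp}(1)}]
We prescribe a foliation and compute the scalar curvature from its lapse, in the spirit of Bartnik \cite{Ba}. Let $a=(1-\tau)/(2-\tau)$ and $0<\kappa\leq a$. Constants below do not depend on $\kappa$. For $(x,s)\in\R^2\times\R$ put
$$\rho=1+e^{s/a},\qquad\Lambda=(\rho^2+|x|^2)^{1/2},$$
$$w=s+\kappa\Big(\log\rho+\int_0^{|x|/\rho}\frac{1-(1+t^2)^{-a/2}}t\,dt\Big),\qquad z=e^w .$$
Direct computation gives
$$w_s=1+\kappa\frac{\rho'}\rho\Big(\frac\rho\Lambda\Big)^a\in[1,2],\qquad\Delta w=\kappa a\rho^a\Lambda^{-2-a},\qquad\p_s\log\Delta w<1 .$$
Define $g=w_s^2\,ds^2+z^{-2}|dx|^2$. The level sets of $s$ are totally umbilic with $H=2$ for the normal $\nu=-\p_s/w_s$. The unit field $\nu$ has divergence $2$, so every set $\{s>s_0\}$ is minimizing. The level sets have $K=z^2\Delta w$, and the lapse $w_s$ is a Jacobi field. By \eqref{gauss},
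$$R+6=2z^2\,\Delta w\,\Big(1-\frac{\p_s\log\Delta w}{w_s}\Big)>0 .$$

It remains to find a chart of order $\tau$. Use $(x,z)$ as coordinates on the half-space, and let $p=z\nabla_xw$, the gradient being taken at fixed $s$. Then
$$g=z^{-2}\big(|dx|^2+(dz-p\cdot dx)^2\big).$$
We have $z\leq Ce^s\Lambda^\kappa\leq C\Lambda^{2a}$ and $\jx\leq\Lambda$. By the choice of $a$ and \eqref{coords},
\begin{equation}\label{decay}
z^2/\Lambda^2\leq C(z/\Lambda^2)^\tau\leq Ce^{-\tau r}.
\end{equation}
Differentiating the formula for $w$ gives, in the coordinates $(x,z)$ and for all $j,k\geq0$,
\begin{equation}\label{p}
|(z\p_z)^k\nabla_x^jp|\leq C\kappa z\Lambda^{-1-j},\qquad|(z\p_z)^kp|\leq C\kappa z\jx\Lambda^{-2}.
\end{equation}
Let $\vartheta$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Set
$$Y(x,z)=-\vartheta(z/\jx)\int_0^zp(x,z')\,dz',\qquad\Psi(x,z)=(x+Y,z).$$
By \eqref{decay} and \eqref{p}, $|\jx^j\nabla_x^jp|\leq C\kappa\jx z^{-1}(z/\jx^2)^\tau$ for all $j\geq0$, and likewise after applying $z\p_z$. Integrating in $z$, we get
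$$|\jx^j(z\p_z)^k\nabla_x^jY|\leq C\kappa\jx e^{-\tau r}.$$

In the frame $z\p_x,z\p_z$, each term of $\Psi^*b-g$ contains a factor $\nabla_xY$, $Y_z+p$ or $p\otimes p$, the other factors being bounded with all frame derivatives. The first and the third are $O(\kappa e^{-\tau r})$ with all frame derivatives. So is the second: it vanishes for $z\leq\jx$, while for $z\geq\jx$ the bounds above apply to $Y_z$ and $p$ separately.

For small $\kappa$ we have $|\nabla_xY|\leq\frac12$ and $|Y|\leq\frac12\jx$. Then $\Psi$ is a diffeomorphism of the half-space and $r\circ\Psi-r$ is bounded. Hence $\Psi_*g$ is AH of order $\tau$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{sharp}(2)}]
Choose half-space coordinates and $Z$ so large that $\{z>Z/2\}$ lies in $\{r>r_0+1\}$. Let $B=\{z>Z\}$. Let $\Omega_j$ minimize the brane action among sets that agree with $B$ on $\{r>j\}$. A subsequence converges to a minimizing set $\Omega$. We must show that $\p\Omega$ does not escape.

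Replacing $\Omega_j$ by $B$ in a unit ball shows that $\p\Omega_j$ has uniformly bounded area in unit balls. Since $\tau>n-1$, the function $e^{-\tau r}$ is integrable. So the hyperbolic action of $\Omega_j'=\Omega_j\cap\{r>r_0+1\}$ exceeds that of $B$ by at most $C$. By \eqref{X}, this means that
\begin{equation}\label{excess}
\int_{\p^*\Omega_j'}\big(1-\langle X,\nu\rangle_b\big)\leq C .
\end{equation}

Fix $\psi\in C_0^\infty(Z/2,2Z)$ with $\psi\geq0$ and $\psi(Z)>0$. On $\R^d$, $d=n-1$, define the compactly supported $BV$ function
$$f_j(x)=\int\psi(z)\,(1_{\Omega_j}-1_B)(x,z)\,dz .$$
Let $S\subset\R^d$ be a Borel set. In the following integrals over $\p^*\Omega_j\cap(S\times\R)$ we use the Euclidean area and the Euclidean normal $(\nu_x,\nu_z)$, so that $\langle X,\nu\rangle_b=-\nu_z$. Integration by parts in $z$ gives $|\int\psi\nu_z|\leq C|S|$. By \eqref{excess}, it follows that $\int\psi\leq C(1+|S|)$ and $\int\psi|\nu_x|^2\leq C$. Therefore
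$$|Df_j|(S)\leq C(1+|S|)^{1/2}.$$

Let $\mu_j(t)=|\{|f_j|\geq t\}|$. Apply the Sobolev inequality to $\min\{(|f_j|-t/2)_+,t/2\}$. For $0<t\leq1$ this gives
$$1+\mu_j(t)\leq Ct^{-2\beta}\big(1+\mu_j(t/2)\big)^\beta,\qquad\beta=\frac d{2d-2}.$$
Here $\beta<1$ because $n\geq4$. Each $\mu_j$ is bounded, so iteration gives $\mu_j(t)\leq C(t)$ independently of $j$. Thus the function $f$ associated with $\Omega$ satisfies $|\{|f|>t\}|<\infty$ for all $t>0$. By lower semicontinuity, \eqref{excess} holds for $\Omega$ in the slab $\{Z/2<z<2Z\}$.

Now translate $\Omega$ horizontally by any divergent sequence and pass to a limit. In the slab, the limit has $\nu=X$ on its boundary, so its characteristic function is a nondecreasing function of $z$ alone. It also has $f=0$, so it agrees with $B$ in the slab. By the regularity theorem for almost minimizers, $\p\Omega$ contains a smooth graph over $\{|x|>t_0\}$ for some $t_0$. This graph lies in a noncompact component.
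\end{proof}

\begin{rema}
Part (2) applies to non-hyperbolic metrics with $R\geq-n(n-1)$. An example of order $n$ is $(1+s^2-2m(s)s^{2-n})^{-1}ds^2+s^2\sigma$ on $\R^n$, where $m$ is small and nondecreasing, vanishes near $0$, and is a positive constant near $\infty$.
\end{rema}

\end{document}
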